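\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[text={155mm,240mm},centering]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{subsection}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\db}{\bar\partial}
\newcommand{\hess}{i\partial\bar\partial}
\newcommand{\ide}{{\rm Id}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

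\begin{document}
\title[Extension of positively curved bundles]{On the extension of positively curved \\ vector bundles across thin sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on an $n$-dimensional complex manifold, a Griffiths semipositive vector bundle extends as a reflexive sheaf across any closed set of zero $(2n-3)$-dimensional Hausdorff measure. We also prove a Thullen type extension theorem across closed pluripolar sets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A holomorphic line bundle on $\bC^2\backslash\{0\}$ need not extend across the origin, but it does if it has a metric of semipositive curvature. In the early 1970s this phenomenon was generalized in two directions. Harvey's theorem on positive currents extends semipositive \emph{line} bundles across \emph{arbitrary closed} sets of zero $(2n-3)$-dimensional Hausdorff measure. Siu's theorem extends semipositive bundles of \emph{any rank} across \emph{analytic} sets of codimension two. These results leave open the case of higher rank and non-analytic singular sets, which is settled by our main theorem. We write $\cH^k$ for the $k$-dimensional Hausdorff measure and $R_h(E)$ for the Chern curvature.

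\begin{thmx}\label{main}
Let $X$ be a complex manifold of dimension $n\geq 2$, let $A\subset X$ be a closed set with $\cH^{2n-3}(A)=0$, and let $j:X\backslash A\to X$ be the inclusion. Let $E$ be a holomorphic vector bundle of rank $r$ on $X\backslash A$ with a smooth hermitian metric $h$. Assume that
$$
\frac{i}{2\pi}R_h(E)+\theta\otimes\ide_E\geq 0
$$
in the sense of Griffiths, for some smooth closed semipositive $(1,1)$-form $\theta$ on $X\backslash A$. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $j_*E$ is a reflexive coherent sheaf on $X$, and it is the only reflexive extension of $E$;
\item $j_*E$ is locally free at every point where the trivial extension of $c_1(E,h)+r\theta$ has Lelong number less than $1$.
\end{enumerate}
\end{thmx}

Nothing is assumed on the size of $h$, $R_h(E)$ or $\theta$ near $A$. By duality, the theorem therefore extends every bundle whose curvature is bounded on one side by some K\"ahler form on $X\backslash A$. The constant $1$ in (ii) is optimal.

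Larger sets can be removed if they are pluripolar.

\begin{thmx}\label{thullen}
Let $P\subset\bC^n$ be a bounded pseudoconvex domain. Let $A\subset P$ be a closed pluripolar set such that every holomorphic function on $P\backslash A$ extends to $P$. Then every holomorphic vector bundle on $P\backslash A$ with a smooth Griffiths semipositive metric extends to a reflexive coherent sheaf on $P$.

In particular, on any complex manifold of dimension $n$, such bundles extend uniquely as reflexive sheaves across closed, locally pluripolar sets $A$ with $\cH^{2n-2}(A)=0$.
\end{thmx}

For semipositive line bundles, Theorem \ref{main} is due to Shiffman \cite{Shi72} when $A$ is analytic, and follows from Harvey \cite{Har74} in general. For Nakano semipositive bundles, extension across analytic sets of codimension two, and Thullen type extension across hypersurfaces, go back to Siu \cite{Siu72}. See also the recent paper of Del\'ecluse and Ivashkovych \cite{DI26}. In those situations the Griffiths semipositive case reduces to the Nakano one by \cite{DS80}. An analogue of Theorem \ref{thullen} for plurisubharmonic functions and complete pluripolar sets was proved by Chen, Wu and Wang \cite{CWW15}.

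The closest result that we know for bundles of higher rank and non-analytic sets is that of Bando and Siu \cite{BS94}. It needs no sign condition, but it requires the curvature to be locally square integrable and $\cH^{2n-4}(A)$ to be locally finite. Neither condition need hold in Theorem \ref{main}.

The sets in Theorem \ref{main} need not be pluripolar: an example is a product of $n$ self-similar Cantor sets of small positive dimension. So they cannot be removed by the usual device of solving $\db$ on the complement of a hypersurface. We first prove (ii) by another method. On each disc of a parallel family that misses $A$, we construct a canonical frame by Birkhoff factorization. The sign of the curvature bounds these frames uniformly, so they extend in the parameter. By Siu's theorem on Lelong numbers, only an analytic set is left. It is removed by $L^2$-estimates, using the regularization of singular metrics from \cite{BP08,Rau15,Ina20}. Theorem \ref{thullen} rests on an $L^2$-estimate on the complement of a closed pluripolar set. Both proofs end with the classical step of generating the bundle by sections and extending their ratios.

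We end the introduction with an application to families of projective manifolds.

\begin{corx}\label{family}
Let $X$ and $A$ be as in Theorem \ref{main}, with $X$ connected. Let $\pi:Y\to X\backslash A$ be a proper holomorphic submersion with connected fibers. If $Y$ carries a positive hermitian line bundle, then $\pi$ is the restriction of a projective morphism of complex spaces $\overline Y\to X$.
\end{corx}

In \S\ref{sec:examples} we show that Theorem \ref{main} fails for singular metrics, even when $A$ is a point. It also fails if $\cH^{2n-2}(A)$ is only assumed to be locally finite. We do not know whether $\cH^{2n-2}(A)=0$ suffices when $A$ is not pluripolar.

\section{Preliminary}
\subsection{Positivity}
We put $dd^c=\frac{i}{\pi}\partial\db$, so that $dd^c\log|z|$ has Lelong number $1$ at the origin. We write psh for plurisubharmonic, and $\Delta_\rho$ for the disc of radius $\rho$. Metrics are smooth unless stated otherwise.

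A hermitian bundle $(E,h)$ is Griffiths semipositive if and only if $|\sigma|^2_{h^*}$ is psh for every local holomorphic section $\sigma$ of $E^*$. In that case $c_1(E,h)\geq0$. For a nowhere vanishing local holomorphic section $\tau$ of $\det E^*$ one has $c_1(E,h)=dd^c\log|\tau|$.

\begin{thm}[Demailly--Skoda \cite{DS80}]\label{thm:DS}
If $(E,h)$ is Griffiths semipositive, then $(E\otimes\det E,\,h\otimes\det h)$ is Nakano semipositive. \qed
\end{thm}

\subsection{Removable sets for functions}
\begin{thm}[Shiffman \cite{Shi68,Shi72}]\label{thm:Shi}
Let $A$ be a closed subset of a complex manifold of dimension $m$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\cH^{2m-1}(A)=0$, then bounded holomorphic functions extend across $A$.
\item If $\cH^{2m-2}(A)=0$, then all holomorphic functions and all psh functions extend across $A$. \qed
\end{enumerate}
\end{thm}

Every meromorphic function on a domain of $\bC^n$ is a quotient of two holomorphic functions \cite{KS67}. Hence, if $P\subset\bC^n$ is a domain and holomorphic functions extend from $P\backslash A$ to $P$, then so do meromorphic functions.

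\begin{lem}\label{lem:unique}
Let $A\subset X$ be closed with $\cH^{2n-2}(A)=0$, and let $\cG$ be a reflexive coherent sheaf on $X$. Then $\cG=j_*(\cG|_{X\backslash A})$.
\end{lem}
\begin{proof}
Dualizing a local presentation of $\cG^*$ gives an exact sequence $0\to\cG\to\cO^a\to\cO^b$. The functor $j_*$ is left exact, and $j_*\cO_{X\backslash A}=\cO_X$ by Theorem \ref{thm:Shi}.
\end{proof}

For such $A$ a reflexive extension is thus unique, and its existence is a local question.

\subsection{Closed positive currents}
\begin{thm}[Harvey \cite{Har74}]\label{thm:Har}
Let $A\subset X$ be closed with $\cH^{2n-3}(A)=0$. Then every closed positive $(1,1)$-current on $X\backslash A$ has locally finite mass near $A$, and its extension by zero is closed. \qed
\end{thm}

\begin{thm}[Siu \cite{Siu74}]\label{thm:Siu}
Let $T$ be a closed positive $(1,1)$-current, with Lelong numbers $\nu(T,x)$.
\begin{enumerate}[label=\textup{(\roman*)}]
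\item For every $c>0$ the set $\{x\mid\nu(T,x)\geq c\}$ is analytic.
\item If $T=dd^c\psi$ near $x\in\bC^n$, then for almost every complex line $\ell$ through $x$ the Lelong number of $\psi|_\ell$ at $x$ is $\nu(T,x)$. \qed
\end{enumerate}
\end{thm}

\subsection{Globally generated bundles}
\begin{lem}\label{lem:generated}
Let $P\subset\bC^n$ be a domain. Let $A\subset P$ be a closed nowhere dense set such that holomorphic functions on $P\backslash A$ extend to $P$. Let $E$ be a holomorphic vector bundle on $P\backslash A$. If $E\otimes\det E$ and $\det E$ are generated by their global sections, then $E$ extends to a reflexive coherent sheaf on $P$.
\end{lem}
\begin{proof}
Note that $P\backslash A$ is connected. Let $G$ be a globally generated bundle of rank $q$ on it. For a given point, the $q$-tuples of sections which form a basis at that point are open and dense in the Fr\'echet space $H^0(P\backslash A,G)^q$. By Baire's theorem, some $q$-tuple is a basis at every point of a given countable set.

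Given finitely many sections, choose a point on each irreducible component of the analytic set where they fail to generate $G$, and add a $q$-tuple which is a basis at all these points. The dimension of that analytic set drops. After at most $n+1$ steps we get sections $s_1,\ldots,s_N$ which generate $G$, with $s_1\wedge\cdots\wedge s_q\not\equiv0$.

Write $s_l=\sum_{i=1}^qf_{il}s_i$. The meromorphic functions $f_{il}$ extend to $P$. Let $\cM_P$ be the sheaf of meromorphic functions. The vectors $(f_{1l},\ldots,f_{ql})$ generate a coherent $\cO_P$-submodule of $\cM_P^q$, whose restriction to $P\backslash A$ is isomorphic to $G$. Its double dual is a reflexive extension of $G$.

Let $\cG_1$ and $\cG_2$ be such extensions of $E\otimes\det E$ and $\det E$. Then $(\cG_1\otimes\cG_2^*)^{**}$ extends $E$.
\end{proof}

\section{Extension theorems}
\subsection{Points of small Lelong number}
The following proposition is the main step in the proof of Theorem \ref{main}.

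\begin{proposition}\label{prop:free}
Let $A\subset X$ be closed with $\cH^{2n-3}(A)=0$, and let $(E,h)$ be Griffiths semipositive of rank $r$ on $X\backslash A$. Let $T$ be the extension of $c_1(E,h)$ given by Theorem \ref{thm:Har}. If $x\in A$ and $\nu(T,x)<1$, then $x$ has a neighborhood $\Omega$ such that $E|_{\Omega\backslash A}$ is holomorphically trivial.
\end{proposition}
\begin{proof}
We shall trivialize $F:=E^*$. Write $T=dd^c\psi$ near $x$. The function $\psi$ is smooth outside $A$.

\medskip
\noindent{\it Step 1: we choose a family of discs.}
Take coordinates centered at $x$. The map $\bC^n\backslash\{0\}\to\bP^{n-1}$ is locally Lipschitz, so it sends $A\backslash\{0\}$ to a set of measure zero. Hence almost every line through $x$ meets $A$ only at $x$. Choose such a line which also satisfies Theorem \ref{thm:Siu}(ii).

After a linear change of coordinates, we get a neighborhood $B\times\Delta_2$ of $x=(0,0)$, where $B\subset\bC^{n-1}$ is a ball, with the following properties. First,
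$$
A\cap(B\times\Delta_2)\subset B\times\overline\Delta_{1/2}.
$$
Second, the measure $dd^c\psi(0,\cdot)$ has mass less than $1$ on $\Delta_1$. Denote the coordinates by $(w,z)$. The mass of $dd^c\psi(w,\cdot)$ on $\Delta_1$ is
\begin{equation}\label{eq:mass}
m(w)=\frac1{2\pi}\int_0^{2\pi}\frac{\partial}{\partial\rho}\Big|_{\rho=1}\psi(w,\rho e^{it})\,dt.
\end{equation}
This is continuous in $w$. After shrinking $B$, we may therefore assume that $m(w)\leq m_0<1$ on $B$.

Let $A'\subset B$ be the projection of $A\cap(B\times\Delta_2)$. It is closed in $B$, and
\begin{equation}\label{eq:null}
\cH^{2n-3}(A')=0,\qquad \cH^{2n-1}(A'\times\Delta_2)=0.
\end{equation}
For $w\notin A'$ the whole disc $\{w\}\times\Delta_2$ lies outside $A$.

\medskip
\noindent{\it Step 2: we choose a frame near the boundary circles.}
Let $\nabla$ be the Chern connection of $F$. Let $\nabla_t$ be the covariant derivative along the circles $t\mapsto(w,e^{it})$. By diagonalizing the holonomy around the circle $w=0$, we find a smooth unitary frame $\mathbf e^0$ of $F$ along this circle such that
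$$
-i\nabla_t\mathbf e^0=\mathbf e^0a,\qquad a={\rm diag}(a_1,\ldots,a_r),\quad 0\leq a_i<1.
$$
Put $\alpha:=\max_ia_i<1$.

The manifold $B\times\{1/2<|z|<2\}$ is Stein and has the homotopy type of a circle. By Grauert's Oka principle, $F$ has a holomorphic frame on it. Express $\mathbf e^0$ in this frame, and approximate the resulting matrix in the $C^1$ norm by a matrix of Laurent polynomials in $z$.

Given $\delta\in(0,1)$, after shrinking $B$ we obtain in this way a number $\eta\in(0,1/4)$ and a holomorphic frame $\mathbf e=(e_1,\ldots,e_r)$ of $F$ on $B\times\{1-2\eta<|z|<1+2\eta\}$ such that
\begin{equation}\label{eq:close}
\|H(w,\cdot)-I\|_{C^1(S^1)}+\|b(w,\cdot)-a\|_{C^0(S^1)}\leq\delta\qquad\text{for all }w\in B.
\end{equation}
Here $H(w,t)$ is the Gram matrix of $\mathbf e$ at $(w,e^{it})$, the matrix $b$ is defined by $-i\nabla_t\mathbf e=\mathbf e\,b$, and we use operator norms. We take $\delta$ so small that
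\begin{equation}\label{eq:delta}
r\delta<1-m_0,\qquad C_0\delta\leq\frac{1-\alpha}4,
\end{equation}
where $C_0$ is the constant in \eqref{eq:fourier} below. It depends only on $r$.

\medskip
\noindent{\it Step 3: we prove a uniform estimate on the discs which miss $A$.}
Fix $w\in B\backslash A'$, and let $\sigma$ be a holomorphic section of $F$ on $\{w\}\times\Delta_{1+2\eta}$. On the unit circle write
$$
\sigma=\mathbf e f,\qquad f(t)=\sum_{k\in\mathbb Z}f_ke^{ikt},\quad f_k\in\bC^r.
$$
The Cauchy--Riemann equation gives $\nabla_{\partial/\partial\rho}\sigma=-i\nabla_t\sigma$ on this circle. Since $|\sigma|^2$ is subharmonic on the disc,
$$
0\leq\frac1{4\pi}\int_0^{2\pi}\frac{\partial|\sigma|^2}{\partial\rho}\,dt
=\frac1{2\pi}\re\int_0^{2\pi}f^*H\Big(-i\frac{df}{dt}+bf\Big)\,dt.
$$
If $H$ and $b$ are replaced by $I$ and $a$, the right side becomes $\sum_kf_k^*(k+a)f_k$. Multiplication by a $C^1$ function is bounded on $L^2(S^1)$ and on $W^{1,2}(S^1)$. By interpolation it is bounded on the Sobolev space of order $1/2$, with norm controlled by the $C^1$ norm. Therefore \eqref{eq:close} yields
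\begin{equation}\label{eq:fourier}
0\leq\sum_k(k+\alpha)|f_k|^2+C_0\delta\sum_k(1+|k|)|f_k|^2.
\end{equation}
By \eqref{eq:delta}, the total coefficient of $|f_0|^2$ is at most $1$. For $k\leq-1$, the total coefficient of $|f_k|^2$ is at most $-(1-\alpha)|k|/2$. We conclude that
\begin{equation}\label{eq:key}
f_k=0\ \text{ for all }k>0\quad\Longrightarrow\quad\sum_{k<0}|f_k|^2\leq\frac2{1-\alpha}|f_0|^2.
\end{equation}
The constant does not depend on $w$.

\medskip
\noindent{\it Step 4: we construct a canonical frame over $B\backslash A'$.}
Use $\mathbf e$ to glue $F$ on $\{|z|<1+2\eta\}$ to the trivial bundle on $\{|z|>1-2\eta\}\cup\{\infty\}$. This gives a holomorphic bundle $\widehat F$ on $(B\backslash A')\times\bP^1$. Its restriction to a fiber splits as
$$
\widehat F_w\simeq\bigoplus_{i=1}^r\cO(d_i).
$$
A section of $\widehat F_w$ is a section $\sigma$ as in Step 3 with $f_k=0$ for $k>0$, and its value at $\infty$ is $f_0$. By \eqref{eq:key}, no nonzero section vanishes at $\infty$. Hence $d_i\leq0$ for all $i$.

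Let us compute $\sum_id_i$. Choose a nowhere vanishing holomorphic section $\tau$ of $\det F$ on $\{w\}\times\Delta_{1+2\eta}$. Near the unit circle write $\tau=g\cdot e_1\wedge\cdots\wedge e_r$. The winding number of $g$ is $-\deg\widehat F_w$. On the unit circle we have
$$
\frac{\partial}{\partial\rho}\log|e_1\wedge\cdots\wedge e_r|=\re\tr b.
$$
Since $dd^c\log|\tau|=dd^c\psi(w,\cdot)$, it follows that
$$
m(w)=\frac1{2\pi}\int_0^{2\pi}\frac{\partial\log|\tau|}{\partial\rho}\,dt
=-\deg\widehat F_w+\frac1{2\pi}\int_0^{2\pi}\re\tr b\,dt.
$$
Thus $\deg\widehat F_w\geq\tr a-r\delta-m_0>-1$ by \eqref{eq:delta}. This forces $d_i=0$ for all $i$.

So every $\widehat F_w$ is trivial. By Grauert's base change theorem, the direct image of $\widehat F$ on $B\backslash A'$ is locally free, with fibers $H^0(\bP^1,\widehat F_w)$. Evaluation at $\infty$ identifies it with $\cO^r$. We obtain a holomorphic frame
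$$
(\sigma_1,\ldots,\sigma_r)=\mathbf e\,\Phi,\qquad\Phi(w,z)=I+\sum_{k<0}\Phi_k(w)z^k,
$$
of $\widehat F$ on all of $(B\backslash A')\times\bP^1$. The displayed formula is valid for $|z|>1-2\eta$.

\medskip
\noindent{\it Step 5: we extend the frame.}
By \eqref{eq:key}, the holomorphic matrices $\Phi_k$ are bounded on $B\backslash A'$, uniformly in $k$. By \eqref{eq:null} and Theorem \ref{thm:Shi}(i), applied in dimension $n-1$, they extend to $B$ with the same bound. Hence $\Phi$ extends holomorphically to $B\times(\{|z|>1\}\cup\{\infty\})$.

The function $\det\Phi(w,\cdot)$ equals $1$ at $\infty$, and it has no zeros when $w\notin A'$. As $B\backslash A'$ is dense, Hurwitz's theorem shows that it has no zeros for any $w\in B$. After shrinking $B$, there is thus a constant $C$ such that
\begin{equation}\label{eq:two}
|\sigma_i|^2\leq C\quad(1\leq i\leq r),\qquad
\log|\sigma_1\wedge\cdots\wedge\sigma_r|-\psi\geq-C
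\end{equation}
on $(B\backslash A')\times\{|z|=1+\eta\}$. On each disc over $B\backslash A'$, the functions $|\sigma_i|^2$ are subharmonic, and $\log|\sigma_1\wedge\cdots\wedge\sigma_r|-\psi$ is harmonic. By the maximum principle, \eqref{eq:two} holds on $(B\backslash A')\times\Delta_1$.

Put $\Omega:=B\times\Delta_1$. In a local frame of $F$ near a point of $\Omega\backslash A$, the coefficients of $\sigma_i$ are bounded and holomorphic outside $A'\times\Delta_1$. By \eqref{eq:null} and Theorem \ref{thm:Shi}(i), each $\sigma_i$ extends to a holomorphic section of $F$ on $\Omega\backslash A$. The second inequality in \eqref{eq:two} persists there by continuity. Therefore $\sigma_1,\ldots,\sigma_r$ is a frame of $F|_{\Omega\backslash A}$.
\end{proof}

\subsection{Sections from \texorpdfstring{$L^2$}{L2}-estimates}\label{sec:L2}
In this subsection $P\subset\bC^n$ is a bounded pseudoconvex domain, $A\subset P$ is a closed set of Lebesgue measure zero, and $\beta:=\hess|z|^2$. We identify sections with $(n,0)$-forms by means of $dz_1\wedge\cdots\wedge dz_n$.

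Let $G$ be a hermitian holomorphic bundle on $P\backslash A$. Fix $x\in P\backslash A$ and a holomorphic section $s_0$ of $G$ near $x$. Let $\kappa$ be a cut-off function which equals $1$ near $x$ and has compact support in the domain of $s_0$. Put
$$
f:=\db(\kappa s_0),\qquad\varphi_\eta:=|z|^2+n\log(|z-x|^2+\eta)\quad(0\leq\eta\leq1),
$$
and $M:=\int|f|_\beta^2e^{-\varphi_0}dV_\beta$. This integral is finite because $f$ vanishes near $x$. Suppose that we can solve
\begin{equation}\label{eq:dbar}
\db u=f\ \text{ on }P\backslash A,\qquad\int_{P\backslash A}|u|^2e^{-\varphi_0}dV_\beta<\infty.
\end{equation}
Then $u$ is holomorphic near $x$. It vanishes at $x$, since $|z-x|^{-2n}$ is not integrable. So $\kappa s_0-u$ is a global holomorphic section with value $s_0(x)$ at $x$. To prove that $G$ is globally generated, it thus suffices to solve \eqref{eq:dbar} for all $x$ and $s_0$.

\begin{lem}\label{lem:singular}
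Assume that $\cH^{2n-2}(A)=0$. Let $S\subset A$ be an analytic subset of $P$. Let $E$ be a holomorphic vector bundle on $P\backslash S$, and let $h$ be a Griffiths semipositive metric on $E|_{P\backslash A}$. Then the restrictions of $E\otimes\det E$ and $\det E$ to $P\backslash A$ are globally generated.
\end{lem}
\begin{proof}
Let $G$ be either of these two bundles. Choose a hypersurface $D\subset P$ containing $S$. Since $P\backslash D$ is Stein, $E$ has sections on it which form a frame outside a hypersurface $D'\subset P\backslash D$. The set $U:=P\backslash(D\cup D')$ is pseudoconvex, and $E|_U$ is trivial.

In this trivialization the dual metric is a matrix valued function $K$ on $U\backslash A$. For every local holomorphic vector $\sigma$, the function $\sigma^*K\sigma$ extends across $A$ as a psh function by Theorem \ref{thm:Shi}(ii). In particular $K$ is locally bounded on $U$.

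Let $\rho_\ep$ be a standard mollifier. On a pseudoconvex open set $U'\Subset U$, the matrix $K_\ep:=K*\rho_\ep$ is smooth and positive definite for small $\ep$. The function
$$
\sigma(z)^*K_\ep(z)\sigma(z)=\int\sigma(z)^*K(z-y)\sigma(z)\,\rho_\ep(y)\,dV(y)
$$
is an average of psh functions, hence psh. So the metric $h_\ep$ dual to $K_\ep$ is Griffiths semipositive. By Theorem \ref{thm:DS}, it induces a Nakano semipositive metric on $G|_{U'}$.

The H\"ormander--Demailly estimate \cite[Th\'eor\`eme 4.1]{Dem82} gives $u$ on $U'$ with $\db u=f$ and
$$
\int_{U'}|u|^2_{h_\ep}e^{-\varphi_\eta}dV_\beta\leq\int_{U'}|f|^2_{\beta,h_\ep}e^{-\varphi_\eta}dV_\beta,\qquad\eta>0.
$$
As $\ep\to0$, the metrics $h_\ep$ converge to $h$ uniformly on compact subsets of $U\backslash A$. This applies in particular to $\overline{U'}\cap{\rm supp}f$. We take weak limits in $L^2_{\rm loc}$ outside $A$: first as $\ep\to0$, then as $\eta\to0$, and finally as $U'$ exhausts $U$. We get a solution of $\db u=f$ on $U\backslash A$ with $\int|u|_h^2e^{-\varphi_0}dV_\beta\leq M$.

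The section $\kappa s_0-u$ is holomorphic on $U\backslash A$ and locally square integrable on $P\backslash A$. It therefore extends holomorphically across $D'\backslash A$, and then across $D\backslash A$. Hence $u$ solves \eqref{eq:dbar}.
\end{proof}

In the next lemma $A$ is not assumed to be complete pluripolar, and we do not use a complete K\"ahler metric on $P\backslash A$. Instead we solve the equation up to an error term, a device which goes back to Demailly \cite{Dem82}.

\begin{lem}\label{lem:polar}
If $A$ is pluripolar, then every Nakano semipositive bundle $G$ on $P\backslash A$ is globally generated.
\end{lem}
\begin{proof}
Fix $\eta>0$ and a pseudoconvex domain $P'\Subset P$. By weak compactness as above, it suffices to solve $\db u=f$ on $P'\backslash A$ with $\int|u|^2e^{-\varphi_\eta}dV_\beta\leq M$.

\medskip
\noindent{\it Step 1: metrics and cut-off functions.}
By Josefson's theorem \cite{Jos78}, there is a psh function $v\not\equiv-\infty$ on $\bC^n$ with $v=-\infty$ on $A$. We may assume that $v<-2$ near $\overline P$. The set $A\cap\overline{P'}$ is compact. So for each $k\geq1$, a sufficiently fine regularization $v_k\geq v$ is a smooth psh function with
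$$
v_k<-1\ \text{ on }\overline{P'},\qquad v_k<-e^{2k}\ \text{ on }A\cap\overline{P'}.
$$
The function $\lambda_k:=-\log(-v_k)$ satisfies
$$
\hess\lambda_k\geq i\partial\lambda_k\wedge\db\lambda_k,\qquad 0\leq-\lambda_k\leq\log(-v).
$$
Let $\omega'$ be a complete K\"ahler metric on $P'$, and put
$$
\omega_k:=\beta+\omega'+\hess\lambda_k.
$$
This metric is complete on $P'$. Since the $\lambda_k$ are psh and bounded in $L^1(P')$, the functions $\tr_\beta\omega_k$ are bounded in $L^1_{\rm loc}(P')$.

Fix a smooth function $\chi:\bR\to[0,1]$ with $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. Put $\chi_k:=\chi(\lambda_k/k)$. Then $\chi_k$ vanishes near $A\cap P'$, it equals $1$ where $v\geq-e^k$, and $|d\chi_k|_{\omega_k}\leq C/k$.

\medskip
\noindent{\it Step 2: approximate solutions.}
Let $\|\cdot\|_k$ and $(\cdot,\cdot)_k$ denote the $L^2$ norm and scalar product on $P'\backslash A$, for the metric $\omega_k$ and the weight $e^{-\varphi_\eta}$. Adjoints are taken in these spaces. The norm of an $(n,0)$-form does not depend on the K\"ahler metric. The norm of an $(n,1)$-form decreases when the metric increases.

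The weighted curvature of $G$ is at least $\beta\otimes\ide$ in the sense of Nakano. The Bochner--Kodaira--Nakano inequality and the Cauchy--Schwarz inequality therefore give, as in \cite[\S\S3--4]{Dem82},
\begin{equation}\label{eq:BKN}
|(f,\gamma)_k|^2\leq M\big(\|\db\gamma\|_k^2+\|\db^*\gamma\|_k^2\big)
\end{equation}
for all smooth $G$-valued $(n,1)$-forms $\gamma$ with compact support in $P'\backslash A$. Because $\omega_k$ is complete on $P'$, the usual truncation and mollification extend \eqref{eq:BKN} to all $\gamma\in{\rm Dom}\,\db\cap{\rm Dom}\,\db^*$ which vanish near $A\cap P'$.

Let $\gamma\in\ker\db\cap{\rm Dom}\,\db^*$. We apply \eqref{eq:BKN} to $\chi_k\gamma$ and obtain
\begin{equation}\label{eq:error}
|(f,\gamma)_k|\leq\sqrt M\,\|\db^*\gamma\|_k+\delta_k\|\gamma\|_k,\qquad
\delta_k:=\frac{C'\sqrt M}k+\|(1-\chi_k)f\|_k.
\end{equation}
Here $\delta_k\to0$, since
$$
\|(1-\chi_k)f\|_k^2\leq\int_{\{v<-e^k\}}|f|_\beta^2e^{-\varphi_0}dV_\beta.
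$$
As $\db f=0$, orthogonal projection onto $\ker\db$ shows that \eqref{eq:error} holds for every $\gamma\in{\rm Dom}\,\db^*$. By the Hahn--Banach theorem, there are forms $u_k$ and $g_k$ on $P'\backslash A$ with
$$
\db u_k+g_k=f,\qquad\|u_k\|_k^2\leq M,\qquad\|g_k\|_k\leq\delta_k.
$$

\medskip
\noindent{\it Step 3: passage to the limit.}
For an $(n,1)$-form $g$, diagonalizing $\omega_k$ with respect to $\beta$ gives
$$
|g|_\beta^2\,dV_\beta\leq(\tr_\beta\omega_k)\,|g|^2_{\omega_k}\,dV_{\omega_k}.
$$
Hence for every compact set $Q\subset P'\backslash A$,
$$
\int_Q|g_k|_\beta\,dV_\beta\leq C_Q\,\delta_k\Big(\int_Q\tr_\beta\omega_k\,dV_\beta\Big)^{1/2}\longrightarrow0.
$$
So any weak limit $u$ of the $u_k$ satisfies $\db u=f$ and the required bound.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{thullen}}
\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{lem:unique}, we may assume that $X$ is a ball $P$. By Theorem \ref{thm:Har}, $\theta$ extends to a closed positive current. We write this current as $dd^c\phi$, where $\phi$ is psh on $P$ and smooth outside $A$. The metric $he^{-2\phi}$ is Griffiths semipositive, and its first Chern form is $c_1(E,h)+r\theta$. So we may assume that $\theta=0$.

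Let $T$ be the trivial extension of $c_1(E,h)$. By Theorem \ref{thm:Siu}, the set $S:=\{x\mid\nu(T,x)\geq1\}$ is analytic. It is contained in $A$, because $T$ is smooth outside $A$. By Proposition \ref{prop:free} and Lemma \ref{lem:unique}, the sheaf $j_*E$ is locally free on $P\backslash S$. This proves (ii).

We apply Lemma \ref{lem:singular} to the bundle $(j_*E)|_{P\backslash S}$. It shows that $E\otimes\det E$ and $\det E$ are globally generated on $P\backslash A$. By Theorem \ref{thm:Shi}(ii) and Lemma \ref{lem:generated}, $E$ has a reflexive coherent extension. By Lemma \ref{lem:unique}, any such extension equals $j_*E$. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thullen}]
Let $E$ be Griffiths semipositive on $P\backslash A$. The bundles $E\otimes\det E$ and $\det E$ are Nakano semipositive, the first one by Theorem \ref{thm:DS}. They are globally generated by Lemma \ref{lem:polar}. Lemma \ref{lem:generated} now gives the first assertion. The second assertion follows by applying the first one on small balls, using Theorem \ref{thm:Shi}(ii) and Lemma \ref{lem:unique}.
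\end{proof}

\subsection{Families of projective manifolds}
\begin{proof}[Proof of Corollary \ref{family}]
Let $L$ be the positive line bundle, and let $d$ be the dimension of the fibers. Since $X\backslash A$ is connected, all the polarized fibers have the same Hilbert polynomial. By Matsusaka's theorem \cite{Mat72}, one power $L^m$ is very ample on every fiber. Then $N:=K_{Y/(X\backslash A)}\otimes L^{(d+2)m}$ is very ample on every fiber as well.

The curvature of $L$ is a K\"ahler form on $Y$. By Berndtsson's theorem \cite{Ber09}, $E:=\pi_*N$ is a vector bundle whose $L^2$ metric is Nakano semipositive. By Theorem \ref{main}, the sheaves $\overline E:=j_*E$ and $j_*{\rm Sym}^kE$ are reflexive and coherent for all $k$.

The bundle $N$ embeds $Y$ in the space $\bP(E)$ of one-dimensional quotients. The embedded fibers have a fixed Hilbert polynomial, so their Castelnuovo--Mumford regularity is bounded. Hence, for a suitable $k$, their equations of degree $k$ form a subbundle $I\subset{\rm Sym}^kE$ which defines $Y$.

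We claim that $j_*I$ is coherent. On a small ball $P\subset X$, choose sections of $j_*{\rm Sym}^kE$ which form a frame at a general point. In this frame, $I$ is generically the kernel of a matrix whose entries are ratios of Pl\"ucker coordinates. These entries are meromorphic on $P\backslash A$, and hence on $P$. After clearing denominators, we get a morphism $j_*{\rm Sym}^kE\to\cO_P^l$. On $P\backslash A$ its kernel is $I$, since both are saturated subsheaves and they agree generically. Thus its kernel on $P$ is $j_*I$, and the claim follows.

The inverse image of $j_*I$ under ${\rm Sym}^k\overline E\to j_*{\rm Sym}^kE$ is therefore coherent. It defines a closed subspace $\overline Y\subset\bP(\overline E)$, whose restriction over $X\backslash A$ is $Y$.
\end{proof}

\subsection{Examples}\label{sec:examples}
\begin{example}[The constant in Theorem \ref{main}(ii)]
On $\bC^3\backslash\{0\}$, let $E$ be the cokernel of $(z_1,z_2,z_3):\cO\to\cO^3$, with the quotient metric. It is Griffiths semipositive. Its first Chern form $dd^c\log|z|$ has Lelong number $1$ at the origin. Its reflexive extension is the cokernel of the same map on $\bC^3$, which is not locally free at the origin.
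\end{example}

\begin{example}[Singular metrics]
Let $(w,z)$ be the coordinates on $\bC^2\backslash\{0\}$, and let $Z:=\{z=0\}$. The sheaf
$$
F:=\ker\big(\cO^2\to\cO_Z,\ (f,g)\mapsto f+e^{1/w}g\big)
$$
is locally free of rank two. The Euclidean metric of $\cO^2$ induces a seminegative metric on $F$ which degenerates along $Z$. So $F^*$ has a Griffiths semipositive singular metric in the sense of \cite{BP08}.

A section $(f,g)$ of $F$ on a punctured ball extends holomorphically to the ball, and $f(w,0)+e^{1/w}g(w,0)=0$. This forces $f=g=0$ on $Z$. Hence $F$ is not globally generated on any punctured ball. It follows that neither $F$ nor $F^*$ has a coherent extension.
\end{example}

\begin{example}[Real codimension two]
Let $A=\bR^2\times\bC^{n-2}$. Let $L$ be the unitary flat line bundle on $\bC^n\backslash A$ with monodromy $-1$ around $A$. Suppose that $L$ has a coherent extension. Its double dual is invertible, so $L$ has a nowhere vanishing section $s$ on $P\backslash A$ for some ball $P$ centered at the origin.

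The function $s^2$ is holomorphic on $P\backslash A$. As $\bR^2$ is totally real in $\bC^2$, it extends to $P$. The extension has no zeros, because $A$ contains no complex hypersurface. So $s^2$ has a single valued square root, which contradicts the monodromy of $L$.
\end{example}

\begin{thebibliography}{CWW15}

\bibitem[BS94]{BS94} S.~Bando and Y.-T.~Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, in: Geometry and analysis on complex manifolds, World Scientific, 1994, 39--50.

\bibitem[Ber09]{Ber09} B.~Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. (2) \textbf{169} (2009), 531--560.

\bibitem[BP08]{BP08} B.~Berndtsson and M.~P\u{a}un, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. \textbf{145} (2008), 341--378.

\bibitem[CWW15]{CWW15} B.-Y.~Chen, J.~Wu and X.~Wang, \emph{Ohsawa--Takegoshi type theorem and extension of plurisubharmonic functions}, Math. Ann. \textbf{362} (2015), 305--319.

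\bibitem[DI26]{DI26} V.~Del\'ecluse and S.~Ivashkovych, \emph{A Thullen-type extension theorem for Nakano semi-positive holomorphic vector bundles}, arXiv:2608.00628.

\bibitem[Dem82]{Dem82} J.-P.~Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{15} (1982), 457--511.

\bibitem[DS80]{DS80} J.-P.~Demailly and H.~Skoda, \emph{Relations entre les notions de positivit\'es de P.~A.~Griffiths et de S.~Nakano pour les fibr\'es vectoriels}, in: S\'eminaire Lelong--Skoda 1978/79, Lecture Notes in Math. \textbf{822}, Springer, 1980, 304--309.

\bibitem[Har74]{Har74} R.~Harvey, \emph{Removable singularities for positive currents}, Amer. J. Math. \textbf{96} (1974), 67--78.

\bibitem[Ina20]{Ina20} T.~Inayama, \emph{$L^2$ estimates and vanishing theorems for holomorphic vector bundles equipped with singular Hermitian metrics}, Michigan Math. J. \textbf{69} (2020), 79--96.

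\bibitem[Jos78]{Jos78} B.~Josefson, \emph{On the equivalence between locally polar and globally polar sets for plurisubharmonic functions on $\bC^n$}, Ark. Mat. \textbf{16} (1978), 109--115.

\bibitem[KS67]{KS67} J.~Kajiwara and E.~Sakai, \emph{Generalization of Levi--Oka's theorem concerning meromorphic functions}, Nagoya Math. J. \textbf{29} (1967), 75--84.

\bibitem[Mat72]{Mat72} T.~Matsusaka, \emph{Polarized varieties with a given Hilbert polynomial}, Amer. J. Math. \textbf{94} (1972), 1027--1077.

\bibitem[Rau15]{Rau15} H.~Raufi, \emph{Singular hermitian metrics on holomorphic vector bundles}, Ark. Mat. \textbf{53} (2015), 359--382.

\bibitem[Shi68]{Shi68} B.~Shiffman, \emph{On the removal of singularities of analytic sets}, Michigan Math. J. \textbf{15} (1968), 111--120.

\bibitem[Shi72]{Shi72} B.~Shiffman, \emph{Extension of positive line bundles and meromorphic maps}, Invent. Math. \textbf{15} (1972), 332--347.

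\bibitem[Siu72]{Siu72} Y.-T.~Siu, \emph{A Thullen type extension theorem for positive holomorphic vector bundles}, Bull. Amer. Math. Soc. \textbf{78} (1972), 775--776.

\bibitem[Siu74]{Siu74} Y.-T.~Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. \textbf{27} (1974), 53--156.

\end{thebibliography}
\end{document}
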